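\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\pa}{\partial}
\newcommand{\vep}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\Mr}{\mathcal{R}}
\newcommand{\MP}{\mathcal{P}}
\newcommand{\ML}{\mathcal{L}}
\newcommand{\MK}{\mathcal{K}}
\newcommand{\MA}{\mathcal{A}}
\newcommand{\MB}{\mathcal{B}}
\newcommand{\MT}{\mathcal{T}}
\newcommand{\fh}{\mathfrak{h}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Boundary layers with large data]{Boundary layer solutions of the Boltzmann equation with large boundary data in half-space}
\author{Claude}
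\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the steady Boltzmann equation in half-space, with a perturbed diffusive reflection condition at the wall and zero Mach number at infinity. Huang and Wang solved this problem for hard spheres when the data are small in a supremum norm with Gaussian weight. We show that smallness in a velocity $L^1$ norm with polynomial weight is enough, so that the amplitude of the data is unrestricted. For Maxwell molecules with angular cutoff and no source term, we remove smallness altogether: every nonnegative incoming distribution whose flux has finite entropy and a finite moment of order $k>4$ generates a boundary layer which converges to a Maxwellian at infinity. No velocities are truncated in the collision operator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Knudsen layer of a gas near a plane wall is governed by the steady Boltzmann equation
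\begin{equation}\label{eq}
\xi\,\pa_xF=Q(F,F)+S,\qquad (x,v)\in\R_+\times\R^3,\qquad \xi:=v_3,
\end{equation}
where $S$ is a source and
\[
Q(F_1,F_2)=Q_+-Q_-=\int_{\R^3}\int_{\Sp}B\,\big\{F_1(v_*')F_2(v')-F_1(v_*)F_2(v)\big\}\,d\omega\, dv_* .
\]
With $V=\frac12(v+v_*)$, $g=v-v_*$ and $\hat g=g/|g|$, we parametrize collisions by
\[
v'=V+\tfrac12|g|\omega,\qquad v_*'=V-\tfrac12|g|\omega,\qquad\cos\theta=\hat g\cdot\omega .
\]
Two kernels are considered:
\begin{itemize}
\item[(HS)] hard spheres, $B=\frac12|g|$;
\item[(M)] cutoff Maxwell molecules, $B=b(\cos\theta)$, where $b$ is even, positive almost everywhere, and $\int_{\Sp}b\,d\omega=1$.
\end{itemize}
In (M), evenness and the normalization of an integrable $b$ can be arranged by symmetrizing $b$ and rescaling $x$.

The linearized half-space problem goes back to Bardos--Caflisch--Nicolaenko \cite{BCN} and Coron--Golse--Sulem \cite{CGS}. Nonlinear layers were constructed by Golse--Perthame--Sulem \cite{GPS} for specular reflection, by Ukai--Yang--Yu \cite{UYY} and Chen--Liu--Yang \cite{CLY} for incoming data, and by Huang--Wang \cite{HW} for diffusive reflection. Jiang--Luo--Wu \cite{JLW} then covered all cutoff kernels with exponent $-3<\gamma\le1$ and all accommodation coefficients. See also \cite{JLWY} for incoming data, and \cite{CCD} for the evolution problem. These nonlinear results concern perturbations of a Maxwellian which are small in a supremum norm with Gaussian weight.

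Far from equilibrium, Arkeryd--Nouri \cite{AN1} obtained $L^1$ solutions in a bounded slab. Their work on the half-space \cite{AN2} uses a collision operator truncated at large velocities and at small values of $\xi$. We know of no earlier existence theorem in half-space for general large data and an operator without velocity truncation. The aim of this paper is to weaken the smallness assumption of \cite{HW} for (HS), and to remove it for (M).

\smallskip

Let $\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$, and define
\[
\MP F(v)=\sqrt{2\pi}\,\mu(v)\int_{u_3<0}|u_3|F(u)\,du,\qquad
\mathcal N_0=\operatorname{span}\{v_1\mu,\ v_2\mu,\ (|v|^2-3)\mu\}.
\]
Given a pressure $p>0$ and a boundary perturbation $R$, the problem of \cite{HW} is to find $f^\infty\in\mathcal N_0$ and a solution of \eqref{eq} with
\begin{equation}\label{bc}
F(0,v)|_{\xi>0}=\MP F(0)+R-(I-\MP)f^\infty,\qquad \lim_{x\to\infty}F=p\mu .
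\end{equation}
Unlike \cite{HW}, we do not divide by $\sqrt\mu$. The data must satisfy
\begin{equation}\label{comp}
\int_{\R^3}(1,v,|v|^2)\,S(x,v)\,dv=0,\qquad \int_{\xi>0}\xi R\,dv=0 .
\end{equation}
Solutions are always \emph{mild}: for almost every $v$, the function $F(\cdot,v)$ is locally absolutely continuous on $[0,\infty)$, the terms $Q_\pm(F,F)(\cdot,v)$ are locally integrable, and the equation holds almost everywhere. We use the norms
\[
\|f\|_{\s,k}=\int_{\R^3}\jv^k[f]_\s\,dv,\quad [f]_\s(v)=\operatorname*{ess\,sup}_{x>0}e^{\s x}|f(x,v)|,\quad |R|_k=\int_{\xi>0}\jv^k|R|\,dv .
\]

\begin{theorem}\label{thmHS}
Assume {\rm(HS)}. Let $k>2$, $p>0$, and let $\s_0>0$ be sufficiently small. There are $\delta_0,\delta_1,C>0$ with the following property. If \eqref{comp} holds and
\begin{equation}\label{small}
\delta:=\|S\|_{\s_0,k}+|R|_{k+1}\le\delta_0,
\end{equation}
then there is exactly one pair $(f,f^\infty)$ with $f^\infty\in\mathcal N_0$ and $\|f\|_{\s_0/2,k+1}\le\delta_1$ such that $F=p\mu+f$ solves \eqref{eq}--\eqref{bc}. It satisfies
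\begin{equation}\label{estHS}
\|f\|_{\s,k+1}+|f^\infty|\le\frac{C\delta}{\s_0-\s},\qquad 0<\s<\s_0 .
\end{equation}
The same estimate bounds the difference of two solutions by the difference of their data.

If $R$ and $e^{\s_0x}\jv^{-1}S$ are also bounded, with no restriction on the size of the bound, then $e^{\s x}f$ is bounded. If they are in addition continuous, then $f$ is continuous outside the grazing set $\{x=0,\ \xi=0\}$.
\end{theorem}

\begin{remark}
The norm of the data in \cite[Theorem 1.1]{HW} dominates \eqref{small}, and for small data of that class the two solutions coincide by uniqueness. Condition \eqref{small} also admits narrow beams of arbitrary height, unbounded data, and tails $|R|\sim|v|^{-q}$ with any $q>6$. The range $k>2$ is the natural one up to the endpoint, since \eqref{comp} involves the second moment of $S$.
\end{remark}

\begin{remark}\label{remP}
At fixed $p$, some integral restriction on $R$ is necessary for nonnegative solutions. Indeed, the momentum flux is constant, so $\int_{\xi>0}\xi^2F(0,v)\,dv\le p$. By \eqref{bc}, the distance from $R$ to $\R\mu+\mathcal N_0$ in $L^1(\{\xi>0\},\xi^2dv)$ is then at most $p$.
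\end{remark}

For arbitrary data we must therefore leave the far field free. We prescribe instead the mass flux $j>0$ that reaches the wall. An accommodation coefficient $\alpha\in(0,1]$ can be included at no cost; diffusive reflection is the case $\alpha=1$. With $\Mr v=(v_1,v_2,-\xi)$, the conditions at the wall are
\begin{equation}\label{bcM}
F(0,v)|_{\xi>0}=(1-\alpha)F(0,\Mr v)+\alpha\MP F(0)+R,\qquad\int_{\xi<0}|\xi|F(0,v)\,dv=j .
\end{equation}
Our main result has no smallness assumption.

\begin{theorem}\label{thmM}
Assume {\rm(M)} and $S=0$. Let $\alpha\in(0,1]$, $j>0$ and $\int_{\xi>0}\xi R\,dv=0$. Suppose that $\Phi:=\sqrt{2\pi}\,j\mu+R/\alpha$ is nonnegative and that, for some $k>4$,
\begin{equation}\label{hyp}
\int_{\xi>0}\xi\,\Phi\,\big(\jv^k+\log_+\Phi\big)\,dv<\infty .
\end{equation}
Then \eqref{eq}, \eqref{bcM} has a solution $F\ge0$, and there is a Maxwellian
\[
M(v)=\frac{\rho_\infty}{(2\pi T_\infty)^{3/2}}\,e^{-|v-u_\infty|^2/(2T_\infty)},\qquad 0<\rho_\infty,T_\infty<\infty,\quad u_{\infty,3}=0,
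\]
such that
\begin{equation}\label{conv}
\lim_{x\to\infty}\Big\{\int_{\R^3}\xi^2\jv^2|F(x,v)-M|\,dv+\int_x^{x+1}\!\!\int_{\R^3}|F-M|\,dv\,dx'\Big\}=0 .
\end{equation}
Moreover, for $x=0$ and for almost every $x>0$,
\begin{equation}\label{inv}
\int_{\R^3}\xi^2\,(1,v_1,v_2,|v|^2)\,F(x,v)\,dv=\rho_\infty T_\infty\,\big(1,\,u_{\infty,1},\,u_{\infty,2},\,|u_\infty|^2+5T_\infty\big).
\end{equation}
\end{theorem}

Taking $\alpha=1$, $j=\int_{\xi>0}\xi\Phi\,dv$ and $R=\Phi-\sqrt{2\pi}j\mu$, we solve the nonlinear Milne problem.

\begin{corollary}
Assume {\rm(M)} and $S=0$. For every nonzero $\Phi\ge0$ satisfying \eqref{hyp} with some $k>4$, equation \eqref{eq} has a solution $F\ge0$ with $F(0,v)|_{\xi>0}=\Phi$ and zero mass flux, which converges to a Maxwellian in the sense of \eqref{conv}.
\end{corollary}

\begin{remark}
Theorem \ref{thmM} asserts neither uniqueness nor a rate of convergence. We have not proved its analogue for hard spheres, for which \eqref{small} remains our hypothesis. What is missing there is a substitute for the last three conservation laws in \eqref{inv}, which we use to control the temperature far from the wall.
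\end{remark}

Let us describe the proofs. For Theorem \ref{thmHS}, we enlarge the function space of the linear theory of \cite{HW} by the splitting method of Gualdani--Mischler--Mouhot \cite{GMM}, where the space $L^1_vL^\infty_x$ and the threshold $k>2$ already appear. Briant--Guo \cite{BG} used this method for evolution problems with boundaries.

For Theorem \ref{thmM}, we work in the mass variable $y$, with $dy=\rho\,dx$ and $\rho=\int F\,dv$. We approximate the half-line by slabs $(0,d)$ with a specular far end, as in \cite{GPS,HW}. The mass variable and the use of entropy dissipation against concentration are taken from \cite{AN1}. The difficulty is that entropy gives no evident bound for the temperature as $d\to\infty$.

In the slab, the fluxes of mass, tangential momentum and energy vanish. The classical moment formulas for Maxwell molecules (see \cite{IT,Sa}) then imply that $K=\int\xi^2|v|^2F\,dv$ does not depend on $y$. We prove that the outgoing particles satisfy
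\[
\int_{\xi<0}|\xi|\,|v|^kF(0,v)\,dv\le C(1+K)^{\frac{k-1}2}.
\]
Their energy flux is bounded by the data. Interpolation gives $K\le C(1+K)^{\frac{k-1}{2(k-2)}}$, and the exponent is less than one.

The displayed estimate is of Povzner type \cite{Po}, but two obstacles arise. Only moments containing the factor $\xi^2$ are controlled at each point, so collisions between fast grazing particles must be shown to be dissipative. Also, fast particles have long free paths, so a cutoff in $y$ alone loses a moment. We overcome both with one test function, which has a narrow ridge along $\xi=0$ and depends on $y/|v|$. Weights mixing position and velocity were used in the perturbative theory in \cite{CLY,JLW}.

Sections \ref{secL} and \ref{secHS} treat hard spheres. Sections \ref{secA} and \ref{secM}, which are independent of them, treat Maxwell molecules. The results that we quote are collected in Appendix \ref{app}.

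We write $\jv=(1+|v|^2)^{1/2}$ and $E=|v|^2+|v_*|^2$. Primes and stars indicate evaluation at $v',v_*,v_*'$. Narrow convergence means convergence against bounded continuous functions. The letters $c,C$ stand for positive constants whose values may change, and $|f^\infty|$ is any fixed norm on $\mathcal N_0$.

\section{Existence for the linearized problem}\label{secL}

Assume (HS) and fix $k>2$, $p>0$. Write
\[
\ML f=-Q(\mu,f)-Q(f,\mu)=\nu f-\MK f,\qquad \nu(v)=2\pi\int_{\R^3}|g|\mu_*\,dv_*\cong\jv,
\]
and let $\kappa(v,u)$ be the kernel of $\MK$. We also use the Gaussian norm $\|f\|_{Y_\s}=\|\jv^3\mu^{-1/2}[f]_\s\|_{L^\infty}$, which dominates every $\|f\|_{\s,k}$. The linear problem is
\begin{equation}\label{lin}
\xi\pa_xf+p\ML f=S,\qquad f(0,v)|_{\xi>0}=\MP f(0)+R-(I-\MP)f^\infty .
\end{equation}

\begin{lemma}\label{lemsplit}
There are $\vartheta\in(0,1)$ and a splitting $\MK=\MA+\MB$ such that $\MA$ has a bounded kernel of compact support, and the kernel $\kappa_\MB$ of $\MB$ satisfies
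\begin{gather*}
\int|\kappa_\MB(v,u)|\jv^k\,dv\le\vartheta^2\nu(u)\langle u\rangle^k,\\
\int|\kappa_\MB(v,u)|\frac{\sqrt{\mu(u)}}{\langle u\rangle^3}\,du\le\vartheta^2\nu(v)\frac{\sqrt{\mu(v)}}{\jv^3}.
\end{gather*}
\end{lemma}

\begin{proof}
Let $\MA$ have the kernel $\kappa\mathbf 1_{\{|v|\le n,\,|u|\le n,\,|v-u|\ge1/n\}}$. If $u',v_*'$ result from the collision of $u$ with $v_*$, the weak form of $Q$ gives
\[
\int|\kappa(v,u)|\jv^kdv\le\iint\tfrac12|u-v_*|\,\mu_*\big(\langle u'\rangle^k+\langle v_*'\rangle^k+\langle v_*\rangle^k\big)\,d\omega\, dv_* .
\]
When $v_*=0$, both $|u'|^2/|u|^2$ and $|v_*'|^2/|u|^2$ are uniformly distributed on $[0,1]$. By dominated convergence, the right side divided by $\nu(u)\langle u\rangle^k$ tends to $4/(k+2)<1$ as $|u|\to\infty$. Choose $\vartheta^2\in(\frac4{k+2},1)$. The first inequality then holds for $|u|\ge u_0$, with $u_0$ independent of $n$. For $|u|\le u_0$, its left side tends to zero uniformly as $n\to\infty$, by \eqref{grad1}.

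By \eqref{grad1} again, the second integral is $O(\jv^{-3}\sqrt{\mu(v)})$. For large $n$ this suffices when $|v|\ge n/2$, because then $\nu\ge cn$. When $|v|\le n/2$, only $|v-u|\ge n/2$ and $|v-u|\le1/n$ contribute, and the $O$ becomes $o$ as $n\to\infty$.
\end{proof}

Define the transport operator
\[
\MT h(x,v)=\int_0^{t_{\mathbf b}}e^{-p\nu t}\,h(x-t\xi,v)\,dt,
\]
with $t_{\mathbf b}=x/\xi$ if $\xi>0$ and $t_{\mathbf b}=\infty$ otherwise. Put $\mathcal ER=\mathbf 1_{\{\xi>0\}}e^{-p\nu x/\xi}R$. Take $\s_0$ so small that Theorem \ref{thmHW} applies and $\s_0|\xi|\le(1-\vartheta)p\nu$. Then
\begin{equation}\label{T}
[\MT h]_\s\le\frac{[h]_\s}{\vartheta p\nu},\qquad[\mathcal ER]_\s\le|R|,\qquad0\le\s\le\s_0 .
\end{equation}
By Lemma \ref{lemsplit}, the operator $p\MT\MB$ has norm at most $\vartheta$ in $Y_\s$. It also has norm at most $\vartheta$ for $\int\nu\jv^k[f]_\s\,dv$, a norm equivalent to $\|f\|_{\s,k+1}$.

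\begin{lemma}\label{lemlin}
Assume \eqref{comp} and $\delta=\|S\|_{\s_0,k}+|R|_{k+1}<\infty$. Then \eqref{lin} has a solution $(f,f^\infty)$, with $f^\infty\in\mathcal N_0$, which satisfies \eqref{estHS}. It is the only solution with $\|f\|_{\s,k+1}<\infty$ for some $\s>0$.
\end{lemma}

\begin{proof}
\emph{Step 1. Existence.} The function $f_1=(I-p\MT\MB)^{-1}(\mathcal ER+\MT S)$ satisfies $\|f_1\|_{\s_0,k+1}\le C\delta$ and
\[
\xi\pa_xf_1+p\ML f_1=S-p\MA f_1,\qquad f_1(0,v)|_{\xi>0}=R .
\]
Let $\varphi_0,\dots,\varphi_4$ denote $1,v_1,v_2,\xi,|v|^2$. Choose bounded, compactly supported $e_i(v)$ with $\int\xi e_i\varphi_l\,dv=\delta_{il}$, and set
\begin{gather*}
f_2=-p\sum_{i=0}^4e_i(v)\int_x^\infty\!\!\int_{\R^3}\varphi_i\,\MA f_1\,du\,dx',\\
\tilde S=p\MA f_1-\xi\pa_xf_2-p\ML f_2,\qquad \tilde R=\MP(f_1+f_2)(0)-f_2(0).
\end{gather*}
Then $\tilde S$ is orthogonal to every $\varphi_l$. The flux $\int\xi(f_1+f_2)\,dv$ is constant and vanishes at infinity. Therefore $\int_{\xi>0}\xi\tilde R\,dv=\int_{\xi>0}\xi R\,dv=0$. The compact supports and \eqref{grad1} give
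\[
\|\tilde S\|_{Y_{\s_0}}+\|\jv^3\mu^{-1/2}\tilde R\|_{L^\infty}\le C\delta .
\]
Let $(f_3,f^\infty)$ be given by Theorem \ref{thmHW} for the data $(\tilde S,\tilde R)$. Then $f=f_1+f_2+f_3$ solves \eqref{lin} and satisfies \eqref{estHS}.

\smallskip
\emph{Step 2. Uniqueness.} Let $S=R=0$; we may assume $\s\le\s_0$. Then $(I-p\MT\MB)f=\mathcal Ef(0)+p\MT\MA f$. The incoming trace is a polynomial times $\mu$, so the right side belongs to $Y_\s$. The Neumann series converges in both norms, whence $f\in Y_\s$.

We may thus multiply the equation of $h=f+f^\infty$ by $h/\mu$ and integrate. At infinity, $\int\xi(f^\infty)^2\mu^{-1}dv=0$. At the wall, $h=\MP h$ for $\xi>0$, so $\int\xi h^2\mu^{-1}dv\le0$ by the Cauchy--Schwarz inequality. Hence $\iint h\,\ML h\,\mu^{-1}\le0$. Since $\ML$ is symmetric and nonnegative in $L^2(\mu^{-1}dv)$, we obtain $\ML h=0$ and $\xi\pa_xf=0$. Thus $f=0$. Finally, $(I-\MP)f^\infty=0$ on $\{\xi>0\}$ forces $f^\infty=0$.
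\end{proof}

\section{Proof of Theorem \ref{thmHS}}\label{secHS}

\noindent\emph{Step 1. Existence, uniqueness and stability.}
We have $[Q_\pm(f,h)]_{\s_0}\le Q_\pm([f]_{\s_0/2},[h]_{\s_0/2})$. Since $\langle v'\rangle\le\jv\langle v_*\rangle$ and $|g|\le\jv\langle v_*\rangle$, it follows that
\begin{equation}\label{bil}
\|Q_\pm(f,h)\|_{\s_0,k}\le C\|f\|_{\s_0/2,k+1}\|h\|_{\s_0/2,k+1}.
\end{equation}
Send $f$ to the solution of \eqref{lin} with source $S+Q(f,f)$, which satisfies \eqref{comp}. By Lemma \ref{lemlin} and \eqref{bil}, this map is a contraction of the ball $\|f\|_{\s_0/2,k+1}\le\delta_1$ if first $\delta_1$ and then $\delta_0$ are small. This proves existence and uniqueness, as well as \eqref{estHS} and its version for differences when $\s=\s_0/2$. Another application of Lemma \ref{lemlin} and \eqref{bil} gives both estimates for every $\s<\s_0$.

\smallskip
\noindent\emph{Step 2. Boundedness.}
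By the symmetry $\omega\to-\omega$, we have $Q(f,f)=\tilde Q(f,h)|_{h=f}$, where
\[
\tilde Q(f,h)=\iint_{\hat g\cdot\omega\ge0}|g|\,\big(f_*'h'-f_*h\big)\,d\omega\, dv_* .
\]
Fix $v$ and $\omega$. On $\{\hat g\cdot\omega\ge0\}$, the map $v_*\mapsto v_*'$ is injective, its Jacobian is $\frac18(1+\hat g\cdot\omega)\ge\frac18$, and $|g|\le\sqrt2\,|v-v_*'|$. Consequently
\begin{equation}\label{tame}
|\tilde Q(f,h)(v)|\le C\jv\,\|\langle\cdot\rangle f\|_{L^1_v}\|h\|_{L^\infty_v}.
\end{equation}
Use a continuous cutoff in $|v-u|$ to write $\MK=\MK_1+\MK_2$, with kernels supported in $\{|v-u|\le2\eta\}$ and $\{|v-u|\ge\eta\}$. By \eqref{grad2}, $\MK_1$ has norm $O(\eta^2)$ on $L^1_v$ and $L_v^\infty$, while $|\MK_2f|\le C_\eta\|\langle\cdot\rangle f\|_{L^1_v}$. The solution $h=f$ satisfies the linear equation
\begin{equation}\label{frozen}
h-\MT\big(p\MK_1h+\tilde Q(f,h)\big)=\mathcal ER+\MT(S+p\MK_2f).
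\end{equation}
For small $\eta$ and $\delta_1$, the operator $h\mapsto\MT(p\MK_1h+\tilde Q(f,h))$ is a contraction for $\|h\|_{\s,1}$ and for $\|e^{\s x}h\|_{L^\infty}$. This follows from \eqref{T}, \eqref{tame} and the proof of \eqref{bil}, and does not involve the amplitude of the data. The right side of \eqref{frozen} is finite in both norms. Thus $f$ is the sum of the Neumann series, and $e^{\s x}f$ is bounded.

\smallskip
\noindent\emph{Step 3. Continuity.}
By dominated convergence, $x\mapsto f(x,\cdot)$ is continuous in $L^1(\jv dv)$. Hence $\MK_2f$ is continuous. If $h$ is bounded and continuous on $\{x>0\}$, then $\MK_1h$ and $\tilde Q(f,h)$ are continuous there too. For the latter, use \eqref{tame} and approximate $f(x,\cdot)$ by continuous functions of compact support.

If $Z$ is continuous on $\{x>0\}$ and $Z/\nu$ is bounded, then $\MT Z$ is continuous outside the grazing set, again by dominated convergence. The same holds for $\mathcal ER$. Every term of the uniformly convergent series of Step 2 is therefore continuous outside the grazing set, and so is $f$. \qed

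\section{Approximate solutions and uniform estimates}\label{secA}

From now on we assume the hypotheses of Theorem \ref{thmM}. Constants depend only on $b,k,\alpha,\Phi$, unless a subscript says otherwise. For $F=F(v)\ge0$ with mass $\rho=\int F\,dv$, we put
\[
G(F)=\frac{Q_+(F,F)}\rho,\qquad D(F)=\frac1{4\rho}\iiint b\,(F'F_*'-FF_*)\log\frac{F'F_*'}{FF_*}\,d\omega\,dv_*dv,
\]
and $G(0)=0$. Then $Q(F,F)=\rho\,(G(F)-F)$, and
\begin{equation}\label{weak}
\int\psi\,(G(F)-F)\,dv=\frac1{2\rho}\iint\Delta\psi\,FF_*,\qquad\Delta\psi:=\int_{\Sp}b\,(\psi'+\psi_*')\,d\omega-\psi-\psi_* .
\end{equation}
Since $b$ is integrable,
\begin{equation}\label{tau}
\tau(t):=\sup_{e\in\Sp,\ s\in\R}\int_{|\omega_3-s|\le t}b(e\cdot\omega)\,d\omega\to0\qquad\text{as }t\to0 .
\end{equation}
The moments that we follow are
\[
(J_0,J_1,J_2,J_4)=\int\xi\,(1,v_1,v_2,|v|^2)F\,dv,\quad(p,K_1,K_2,K)=\int\xi^2(1,v_1,v_2,|v|^2)F\,dv .
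\]

\subsection{An anisotropic Povzner inequality}
For $a\ge0$, let $W_a(r)=r^k/(a^2+r^2)$. This function increases with $r$, and $W_a(\Lambda r)\le\Lambda^kW_a(r)$ for $\Lambda\ge1$.

\begin{lemma}\label{lemweight}
There are an even $C^2$ function $\Omega:[-1,1]\to[1,\infty)$ and constants $c,C,\delta>0$ such that $\psi_a(v)=|v|^2W_a(|v|)\,\Omega(\xi/|v|)$ satisfies, for all $a\ge0$,
\begin{equation}\label{pair}
\Delta\psi_a\le W_a(\sqrt E)\Big\{-c|g|^2+C(\xi^2+\xi_*^2)\,\mathbf 1_{\{\min(|v|,|v_*|)\ge\delta\sqrt E\}}\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
By homogeneity in $(a,v,v_*)$, we may take $E=1$. All velocities below then lie in the unit ball. After division by $W_a(1)$, the test function is $\psi=w\,\Omega(\xi/|v|)$, where
\[
w(v)=\frac{|v|^{k+2}}{t+(1-t)|v|^2},\qquad t=\frac{a^2}{1+a^2},\qquad|v|^{k+2}\le w\le|v|^k .
\]
We allow all $t\in[0,1]$. The Hessian $\nabla^2\psi$ is jointly continuous in $(t,v)$, being $O(|v|^{k-2})$ at the origin. Write $g=re$ with $r\ge0$ and $e\in\Sp$. Taylor's formula gives
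\[
\frac{\Delta\psi}{r^2}=\frac14\int_{\Sp}b\int_{-1}^1(1-|s|)\Big\{\omega\cdot\nabla^2\psi\big(V+\tfrac{sr}2\omega\big)\omega-e\cdot\nabla^2\psi\big(V+\tfrac{sr}2e\big)e\Big\}\,ds\,d\omega .
\]
Thus $\Delta\psi/r^2$ is continuous on the compact set of $(t,V,r,e)$ with $2|V|^2+r^2/2=1$. In the same way $|\Delta w|\le C_0r^2$, where $C_0$ depends only on $k$.

It suffices to make $\Delta\psi/r^2$ negative on the two closed sets
\[
\Sigma_1=\{V_3=e_3=0\},\qquad\Sigma_2=\{v=0\text{ or }v_*=0\}.
\]
Indeed, by compactness, $\Delta\psi\le-cr^2$ then holds whenever $\max(|V_3|,|e_3|)<\delta$ or $\min(|v|,|v_*|)<\delta$, for some $\delta>0$. At all other points $|\Delta\psi|\le Cr^2$ and $\xi^2+\xi_*^2=2V_3^2+\frac12r^2e_3^2\ge\frac12\delta^2r^2$, which gives \eqref{pair}.

We take $\Omega(s)=1+H\beta(s/\eta)$ with $\beta(s)=(1-s^2)_+^3$. Note that $1-\beta(s)\ge\min(1,s^2)$. Put
\[
c_1=3^{-k-2},\qquad c_2=1-\int_{\Sp}b\,\big(\cos^k\tfrac\theta2+\sin^k\tfrac\theta2\big)d\omega\in(0,1),\qquad H=\frac{2C_0+2}{c_1}.
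\]
Choose $t_0>0$ with $\tau(t_0)\le\frac12$, and $r_0\in(0,\frac12]$ with $(2C_0+1)r_0^2\le c_1$. Finally choose $\eta>0$ so small that
\[
\frac{c_1t_0^2}{4\eta^2}\ge2C_0+1,\qquad2H\,\tau(2\eta/r_0)\le\frac{c_2}2 .
\]
Below, $\beta'$ means $\beta(\xi'/(\eta|v'|))$, and similarly for $\beta_*'$. If $\beta'\ne0$, then $|V_3+\frac r2\omega_3|\le\eta$. Hence
\begin{equation}\label{ridge}
H\int_{\Sp}b\,(w'\beta'+w_*'\beta_*')\,d\omega\le2H\tau(2\eta/r)\le\frac{c_2}2\qquad\text{for }r\ge r_0 .
\end{equation}

\emph{Case 1. $\Sigma_1$ with $0<r\le r_0$.} Here $\xi=\xi_*=0$, and $|v'|,|v_*'|\ge\frac13$, so $w',w_*'\ge c_1$. Also $|\xi'|=|\xi_*'|=\frac r2|\omega_3|$. Keeping only $|\omega_3|>t_0$ in the integral, we find
\begin{align*}
\Delta\psi&=(1+H)\Delta w-H\int_{\Sp}b\,\{w'(1-\beta')+w_*'(1-\beta_*')\}\,d\omega\\
&\le2HC_0r^2-Hc_1\min\Big(1,\frac{r^2t_0^2}{4\eta^2}\Big)\le-Hr^2 .
\end{align*}
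The bound for $\Delta\psi/r^2$ extends to $r=0$ by continuity.

\emph{Case 2. $\Sigma_1$ with $r\ge r_0$.} We have $w+w_*\ge c_1$ and $r^2\le2$. By \eqref{ridge}, $\Delta\psi\le2C_0+\frac12c_2-Hc_1\le-1$.

\emph{Case 3. $\Sigma_2$.} Here $r=1$ and $\psi+\psi_*\ge1$. The speeds after collision are $\cos\frac\theta2$ and $\sin\frac\theta2$. By \eqref{ridge}, $\Delta\psi\le(1-c_2)+\frac12c_2-1<0$.
\end{proof}

For a nonincreasing function $\chi:[0,\infty)\to[0,1]$, define
\[
N_a^\chi(F)=\frac1\rho\iint\chi(E)\,|g|^2W_a(\sqrt E)\,FF_*\,dv\,dv_* .
\]
We omit $\chi$ when $\chi\equiv1$, and we write $N=N_1$. Restricting to $|v_*|\le\ell$ and $|v|\ge2\ell$ shows that, for any $\ell>0$,
\begin{equation}\label{Nlow}
N_a^\chi(F)\ge\frac1{4\rho}\int_{|v|\le\ell}F\,dv\ \int_{|v|\ge2\ell}\chi(|v|^2+\ell^2)\,|v|^2W_a(|v|)\,F\,dv .
\end{equation}

\begin{lemma}\label{lempov}
Let $0\le F\in L^1(\jv^kdv)$ be nonzero, and suppose that
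\begin{equation}\label{ell}
p\le\ell^2\int_{|v|\le\ell}F\,dv .
\end{equation}
Then, with constants independent of $a,\ell,\chi$ and $F$,
\[
\frac1{2\rho}\iint\chi(E)\,\Delta\psi_a\,FF_*\le-cN_a^\chi(F)+Cp\,W_a(\ell).
\]
\end{lemma}

\begin{proof}
We estimate the positive term of \eqref{pair}. Let $\Lambda\ge\max(1,2/\delta)$. The pairs with $E\le\Lambda^2\ell^2$ contribute at most $C\Lambda^kpW_a(\ell)$. For the other pairs in the support of that term, $|v|,|v_*|\ge\delta\Lambda\ell$. Moreover $\chi(E)\le\chi(|v|^2+\ell^2)$ and $W_a(\sqrt E)\le CW_a(|v|)$. By symmetry we may replace $\xi^2+\xi_*^2$ with $2\xi_*^2$, so these pairs contribute at most
\[
\frac{Cp}\rho\int_{|v|\ge\delta\Lambda\ell}\chi(|v|^2+\ell^2)\,W_a(|v|)\,F\,dv\le\frac C{\Lambda^2}N_a^\chi(F).
\]
The last inequality uses \eqref{ell} and \eqref{Nlow}. It remains to fix $\Lambda$ large.
\end{proof}

\subsection{The penalized problem in a slab}
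For $d\ge1$ and $0<\vep\le1/d$, consider
\begin{equation}\label{slab}
\begin{cases}
\xi\pa_yF=G(F)-F+\vep(\mu-F),&0<y<d,\\
F(0,v)=(1-\alpha)F(0,\Mr v)+\alpha\Phi(v),&\xi>0,\\
F(d,v)=F(d,\Mr v),&\xi<0 .
\end{cases}
\end{equation}
Let $\fh(F)=F\log(F/\mu)-F+\mu\ge0$. By \eqref{hyp}, $H_\Phi:=\alpha\int_{\xi>0}\xi\,\fh(\Phi)\,dv$ is finite. We shall use Young's inequality
\begin{equation}\label{young}
sF\le\fh(F)+e^s\mu,\qquad s\ge0 .
\end{equation}

\begin{lemma}\label{lemslab}
Problem \eqref{slab} has a solution $F\ge0$ with $\jv^kF\in L^1((0,d)\times\R^3)$ such that
\begin{gather}
\int_{\xi<0}|\xi|\big\{\fh(F)+\jv^2F\big\}(0,v)\,dv+\vep\int_0^d\!\!\int\fh(F)+\int_0^dD(F)\,dy\le C,\label{ent}\\
p(y)\le p_1,\qquad|p(y)-p(0)|\le C\vep d,\label{pbd}\\
\vep\int_0^d\!\!\int\jv^kF+\int_0^d\frac1\rho\int\jv^kF\,dv\,dy\le C_d .\label{Cd}
\end{gather}
Here $C$ and $p_1$ are independent of $d$ and $\vep$, and $C_d$ is independent of $\vep$.
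\end{lemma}

\begin{proof}
\emph{Step 1. The linear problem.} Given $0\le Z\in L^1((0,d)\times\R^3)$, let $F=\mathcal SZ$ solve \eqref{slab} with $Z$ in place of $G(F)$. For each pair $v,\Mr v$, this is a linear differential equation along a closed loop, with attenuation factor $(1-\alpha)e^{-2(1+\vep)d/|\xi|}<1$. So $F$ exists, is unique, and is positive for $0<y<d$. For a weight $\varphi(v)\ge0$ which is even in $\xi$, integration along the loops gives
\begin{equation}\label{loop}
\alpha\int_{\xi<0}|\xi|\varphi F(0)+(1+\vep)\iint\varphi F=\alpha\int_{\xi>0}\xi\varphi\Phi+\iint\varphi\,(Z+\vep\mu).
\end{equation}
In particular the affine map $\mathcal S$ is continuous on $L^1$, and hence weakly continuous. Let $I(Z,F)=Z\log(Z/F)-Z+F\ge0$. Then
\[
\xi\pa_y\fh(F)\le(Z-F)\log\frac F\mu-\vep\fh(F)=\fh(Z)-(1+\vep)\fh(F)-I(Z,F).
\]
Using the convexity of $\fh$ at $y=0$, we obtain
\begin{equation}\label{loopH}
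\alpha\int_{\xi<0}|\xi|\fh(F(0))+(1+\vep)\iint\fh(F)+\iint I(Z,F)\le H_\Phi+\iint\fh(Z).
\end{equation}

\emph{Step 2. A fixed point.} Let $\chi_n(E)=\min\{1,(2-E/n)_+\}$, and define
\[
G_n(F)=\frac1\rho\int\Big\{\chi_n\int b\,F'F_*'\,d\omega+(1-\chi_n)FF_*\Big\}\,dv_*,\qquad G_n(0)=0 .
\]
This function has mass $\rho$, and
\begin{equation}\label{Gn}
\int\fh(G_n(F))\,dv\le\int\fh(F)\,dv,\qquad\int|v|^kG_n(F)\,dv\le\int|v|^kF\,dv+(2n)^{k/2}\rho .
\end{equation}
To prove the first inequality, normalize $\rho=1$. The expression in braces is then a symmetric probability density with marginal $G_n(F)$. By Jensen's inequality, its entropy relative to $\mu\mu_*$ is at most that of $FF_*$. That entropy is also at least the sum of the relative entropies of the two marginals. The same proof applies to $G$.

Let $\mathcal C$ be the set of $F\ge0$ with
\[
\iint\fh(F)\le H_\Phi/\vep,\qquad\iint|v|^kF\le A_1,\qquad\|\xi\pa_yF\|_{L^1}\le A_2 .
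\]
It is convex and weakly compact in $L^1$. By \eqref{young} and \eqref{loop}--\eqref{Gn}, it is nonempty and invariant under $\mathcal SG_n$ if $A_1$ and then $A_2$ are large.

Suppose that $F_m\rightharpoonup F$ in $\mathcal C$, and let $\varphi(v)$ be bounded. The functions $\int_{|\xi|\ge\eta}\varphi F_m\,dv$ are bounded in $W^{1,1}(0,d)$. The contribution of $|\xi|<\eta$ is uniformly small in $L^1(0,d)$ as $\eta\to0$. Hence $\int\varphi F_m\,dv$ converges strongly in $L^1(0,d)$. Along a subsequence, $F_m(y)\to F(y)$ narrowly for almost every $y$. Since $\int b\,\varphi(v')\,d\omega$ is continuous in $(v,v_*)$ for continuous $\varphi$, also $G_n(F_m(y))\to G_n(F(y))$ narrowly. By \eqref{Gn}, the sequence $G_n(F_m)$ is weakly relatively compact, so it converges weakly to $G_n(F)$. The weak topology of $\mathcal C$ is metrizable, and the Schauder--Tychonoff theorem yields $F^n=\mathcal SG_n(F^n)$.

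\smallskip
\emph{Step 3. Bounds independent of $n$.} By \eqref{loopH}, \eqref{Gn} and \eqref{young} with $s=\jv^2/4$, the first two terms of \eqref{ent} are bounded for $F^n$. Taking $s=1$ gives $\vep\iint F^n\le C$. By \eqref{loop}, the equation can be tested against any function which is $O(\jv^k)$. In particular
\[
J_0'=\vep(1-\rho),\qquad J_0(d)=0,\qquad p'=-\vep J_0 .
\]
Thus $|J_0|\le C$. Since $p(0)\le C$, we obtain \eqref{pbd}.

For $\xi>0$ we have $F^n\ge\alpha\Phi e^{-2d/\xi}$. So there is $\ell_d$ such that
\begin{equation}\label{elld}
\ell_d^2\int_{|v|\le\ell_d}F^n(y,v)\,dv\ge p_1,\qquad0\le y\le d .
\end{equation}
Test the equation against $\psi_0$, which is even in $\xi$ and comparable to $|v|^k$. Lemma \ref{lempov} gives
\begin{equation}\label{povd}
\vep\iint|v|^kF^n+\int_0^dN_0^{\chi_n}(F^n)\,dy\le C_d .
\end{equation}

\emph{Step 4. The limit $n\to\infty$.} By \eqref{povd}, all $F^n$ lie in one set of the form $\mathcal C$. Also $\int|v|^kG_n(F)\le C\int|v|^kF$, uniformly in $n$. The argument of Step 2 gives a weak limit with $F=\mathcal SG(F)$ and $\jv^kF\in L^1$. Step 3 now applies to $F$ itself, with $\chi\equiv1$. This proves \eqref{pbd}, and \eqref{Cd} follows from \eqref{povd}, \eqref{elld} and \eqref{Nlow}.

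Finally, $\fh(F)$, $\fh(G(F))$ and $I(G(F),F)$ are integrable by \eqref{loopH}. Hence so are $F\log(F/\mu)$ and $G(F)\log(F/\mu)$. This justifies the usual symmetrization
\[
\int\big\{\fh(F)-\fh(G(F))+I(G(F),F)\big\}\,dv=\int(F-G(F))\log\frac F\mu\,dv=D(F).
\]
Inserting it into \eqref{loopH} completes the proof of \eqref{ent}.
\end{proof}

\subsection{Estimates independent of the slab}
The next lemma is the main step towards Theorem \ref{thmM}.

\begin{lemma}\label{lemunif}
There are solutions $F_n$ of \eqref{slab} with $d=n$ and $\vep=\vep_n$, and constants $c_0,\ell,C>0$ independent of $n$, with the following properties.

\noindent{\rm(a)} For every $y\in[0,n]$ and every $z\in\R^2\times\{0\}$, the function $F=F_n(y)$ satisfies
\begin{equation}\label{nondeg}
\int\xi^2F\,dv\le p_1,\qquad\int_{|v|\le\ell}F\,dv\ge c_0,\qquad\int\xi^2|v-z|^2F\,dv\ge c_0 .
\end{equation}
{\rm(b)} The moments $p,K_1,K_2,K$ are bounded by $C$, and their oscillations on $[0,n]$ tend to zero. The quantities $\sup_y|J_i|$, $i=0,1,2,4$, and $\vep_n\iint(F_n+\mu)$ also tend to zero.

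\noindent{\rm(c)} For $0\le y_0\le n-1$,
\[
\int_{\xi<0}|\xi|\big\{\fh(F_n)+\jv^kF_n\big\}(0,v)\,dv+\int_0^nD(F_n)\,dy+\int_{y_0}^{y_0+1}N(F_n)\,dy\le C .
\]
\end{lemma}

\begin{proof}
Fix $d$, and let $F$ be given by Lemma \ref{lemslab}. We write $o(1)$ for quantities that tend to zero as $\vep\to0$ with $d$ fixed.

\smallskip
\emph{Step 1. Conserved quantities.} By \eqref{young} and \eqref{ent}, $\vep\iint F\le(C+\vep de^s)/s$ for every $s>0$. So $\vep\iint F=o(1)$, and interpolation with \eqref{Cd} gives $\vep\iint\jv^3F=o(1)$. The fluxes $J_0,J_1,J_2,J_4$ vanish at $y=d$, and only the penalization contributes to their derivatives. They are therefore $o(1)$, uniformly on $[0,d]$.

Put $\lambda=\frac32\int b\sin^2\theta\,d\omega$. Then $\int b\,\omega\otimes\omega\,d\omega-\hat g\otimes\hat g=\lambda(\frac13\mathrm{Id}-\hat g\otimes\hat g)$, so that
\[
\Delta(\xi v_i)=-\tfrac\lambda2g_3g_i\quad(i=1,2),\qquad\Delta(\xi|v|^2)=\lambda\big(\tfrac13|g|^2V_3-g_3\,V\cdot g\big).
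\]
With $u=\rho^{-1}\int vF\,dv$, formula \eqref{weak} becomes
\begin{align*}
\int\xi v_i\,(G(F)-F)\,dv&=-\frac\lambda2\,(J_i-J_0u_i),\qquad i=1,2,\\
\int\xi|v|^2(G(F)-F)\,dv&=-\frac\lambda3\Big\{J_4+J_1u_1+J_2u_2+\frac{J_0}\rho\int(\xi^2-2|v|^2)F\,dv\Big\}.
\end{align*}
By \eqref{Cd}, both right sides are $o(1)$ in $L^1(0,d)$. Together with \eqref{pbd}, this shows that $p,K_1,K_2,K$ have oscillation $o(1)$.

Let $p_0=\frac\alpha2\int_{\xi>0}\xi^2\Phi\,dv$ and $\bar K=\max_{[0,d]}K<\infty$. For small $\vep$, we have $p(y)\ge p_0$ and $\bar K\le K(0)+1$. Define $\ell^2=4\bar K/p_0$. Then
\[
\int_{|v|^2>\ell^2/2}\xi^2F\,dv\le\frac{2\bar K}{\ell^2}\le\frac p2,\qquad\text{hence}\qquad\frac p2\le\frac{\ell^2}2\int_{|v|\le\ell}F\,dv .
\]
Thus \eqref{ell} holds at every $y$.

\smallskip
\emph{Step 2. A localized moment estimate.} Fix $y_0\in[0,d]$, and put $a(y)=|y-y_0|/L$, where $L\ge1$ will be chosen below. The function $\phi_a=\pa_a\psi_a=-2a\psi_a/(a^2+|v|^2)$ satisfies
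\[
|\phi_a|\le C|v|^{k-1},\qquad|\nabla_v\phi_a|\le CW_a(|v|).
\]
Hence $|\phi_a(v)-\phi_a(v_*)|\le C|g|W_a(\sqrt E)$. Since the mass flux almost vanishes, we can write the transport error as an integral over pairs:
\[
\int\xi\phi_aF\,dv=\frac1{2\rho}\iint g_3\,\{\phi_a(v)-\phi_a(v_*)\}\,FF_*+\frac{J_0}\rho\int\phi_aF\,dv .
\]
The first term is bounded by $CN_a(F)$ in absolute value. By \eqref{Cd}, the second is $o(1)$ in $L^1(0,d)$, uniformly in $y_0$. Testing \eqref{slab} against $\psi_{a(y)}$ and applying Lemma \ref{lempov}, we get
\[
\frac d{dy}\int\xi\psi_{a(y)}F\,dv\le-\Big(c-\frac CL\Big)N_{a(y)}(F)+Cp_1W_{a(y)}(\ell)+q(y),
\]
where $\|q\|_{L^1(0,d)}=o(1)$. Fix $L$ with $C/L\le c/2$. We have $\int_\R W_{a(y)}(\ell)\,dy=\pi L\ell^{k-1}$, and the flux on the left vanishes at $y=d$. For small $\vep$, integration over $(0,d)$ therefore yields
\begin{equation}\label{key}
\int_{\xi<0}|\xi|\,\psi_{a(0)}F(0,v)\,dv+\int_0^dN_{a(y)}(F)\,dy\le C(1+\bar K)^{\frac{k-1}2},
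\end{equation}
with $C$ independent of $d$ and $y_0$.

\smallskip
\emph{Step 3. Closing the estimate.} Take $y_0=0$, so that $\psi_{a(0)}\ge|v|^k$. By the boundary condition, H\"older's inequality, \eqref{ent} and \eqref{key},
\begin{align*}
\bar K&\le C+2\int_{\xi<0}|\xi||v|^3F(0,v)\,dv\\
&\le C+2\Big(\int_{\xi<0}|\xi||v|^2F(0)\Big)^{\frac{k-3}{k-2}}\Big(\int_{\xi<0}|\xi||v|^kF(0)\Big)^{\frac1{k-2}}\le C(1+\bar K)^{\frac{k-1}{2(k-2)}} .
\end{align*}
Since $k>3$, we conclude that $\bar K\le C$. So $\ell\le C$, and \eqref{ell} gives the second bound in \eqref{nondeg}, once $\ell$ is replaced by its upper bound. Next,
\[
\min_{z\in\R^2\times\{0\}}\int\xi^2|v-z|^2F\,dv=K-\frac{K_1^2+K_2^2}p .
\]
This quantity has oscillation $o(1)$, and at $y=0$ it is at least $\alpha\int_{\xi>0}\xi^4\Phi\,dv>0$. This proves the third bound. Finally $N_{a(y)}\ge N$ for $|y-y_0|\le1$, so (c) follows from \eqref{ent} and \eqref{key}. For each $d=n$, choose $\vep_n$ so small that all the above holds and each $o(1)$ is at most $1/n$.
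\end{proof}

\section{Proof of Theorem \ref{thmM}}\label{secM}

\subsection{Compactness in velocity}
We begin with a form of the smoothing property of $Q_+$ discovered by Lions \cite{Li}. The operator $G$ extends to measures by \eqref{weak}. We denote the total variation norm by $\|\cdot\|$.

\begin{lemma}\label{lemfour}
Let the probability measures $f_m$ converge narrowly to a measure $f$ without atoms. Then $G(G(f))$ is absolutely continuous, and $\|G(G(f_m))-G(G(f))\|\to0$.
\end{lemma}

\begin{proof}
Choose an even $C^1$ kernel $b_\eta\ge0$ of integral one with $\|b-b_\eta\|_{L^1(\Sp)}\le\eta$, and let $Q_+^\eta$ be its gain operator. Let $h_m$ and $h$ be obtained from $Q^\eta_+(f_m,f_m)$ and $Q^\eta_+(f,f)$ by inserting a continuous cutoff with values in $[0,1]$, equal to $0$ for $|g|\le\eta$ and to $1$ for $|g|\ge2\eta$. Then $h_m\to h$ narrowly, and
\[
\|G(G(f_m))-Q_+^\eta(h_m,h_m)\|\le3\eta+2\,(f_m\otimes f_m)\{|g|\le2\eta\}.
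\]
The same bound holds for $f$ and $h$. Since $f$ has no atoms, the upper limit in $m$ of the right side tends to zero with $\eta$. So it suffices to treat $Q_+^\eta(h_m,h_m)$ for fixed $\eta$.

An integration by parts in the polar angle about $\zeta$ gives
\[
\Big|\int_{\Sp}b_\eta(\hat g\cdot\omega)\,e^{-i|g|\omega\cdot\zeta/2}\,d\omega\Big|\le\frac{C_\eta}{|g||\zeta|}.
\]
Hence $|\hat h_m(\zeta)|\le C_\eta\langle\zeta\rangle^{-1}$. In \eqref{bob} we have $|\zeta^+||\zeta^-|=\frac12|\zeta|^2\sin\theta$, where $\theta$ is the angle between $\zeta$ and $\omega$. As $1/\sin\theta$ is integrable on $\Sp$, the Fourier transforms of $Q_+^\eta(h_m,h_m)$ are bounded by $C_\eta\langle\zeta\rangle^{-2}\in L^2(\R^3)$. They converge pointwise, so $Q_+^\eta(h_m,h_m)\to Q_+^\eta(h,h)$ in $L^2$. These functions are nonnegative and their masses converge, so the convergence also holds in $L^1$.
\end{proof}

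Let $P=bFF_*/\rho$ and $P'=bF'F_*'/\rho$, viewed as densities in $(v,v_*,\omega)$. As in \cite{DL,AN1}, we use that for $\Lambda>1$,
\begin{equation}\label{DL}
P\le\Lambda P'+\frac{\mathcal D}{\log\Lambda},\qquad P'\le\Lambda P+\frac{\mathcal D}{\log\Lambda},\qquad\mathcal D:=(P'-P)\log\frac{P'}P .
\end{equation}
The integral of $\mathcal D$ is $4D(F)$.

\begin{lemma}\label{lemcomp}
Let $0\le F_m\in L^1(\jv^kdv)$ satisfy \eqref{nondeg}, $\int\xi F_m\,dv\to0$, and $\sup_m\{N(F_m)+D(F_m)\}<\infty$. Then $\int\jv^kF_m\,dv$ is bounded. If a subsequence converges narrowly to $F$, then $F\in L^1(\jv^kdv)$, the moments of order at most four converge, and, along that subsequence,
\[
N(F)\le\liminf N(F_m),\qquad D(F)\le\liminf D(F_m).
\]
If moreover $D(F_m)\to0$, then $F$ is a Maxwellian and the subsequence converges in $L^1$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on the sequence, and we pass to subsequences freely. Let $\rho_m\ge c_0$ be the mass of $F_m$, let $f_m=F_m/\rho_m$, and let $u_m$ be the mean of $f_m$.

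\smallskip
\emph{Step 1. Tails.} Since $E\ge|g|^2/2$, we have $|g|^2W_1(\sqrt E)\ge c(|g|-1)_+^k$. Jensen's inequality in $v_*$ gives $\int(|v-u_m|-1)_+^kF_m\,dv\le C$. The second bound in \eqref{nondeg} then shows that $u_m$ is bounded. Consequently
\begin{equation}\label{tail}
\int_{|v|\ge C}|v|^kF_m\,dv\le C .
\end{equation}
We may assume that $f_m$ converges narrowly to a probability measure $f$. It satisfies $\int\xi\,df=0$.

\smallskip
\emph{Step 2. The measure $f$ has no atoms.} Suppose that $f(\{z\})>0$. If $\int_{|v-z|>\eta}F_m\to0$ for every $\eta>0$, then $f$ is the Dirac mass at $z$, and $z_3=0$. By \eqref{tail} and $k>4$, we would have $\limsup\int\xi^2|v-z|^2F_m\le\eta^2p_1$ for every $\eta$, contrary to \eqref{nondeg}. We may thus assume that $\int_{|v-z|>\eta}F_m\ge c_1$ for some $\eta,c_1>0$.

For $0<r<\eta/2$, let $U=\{|v-z|<r,\ |v_*-z|>\eta\}$. Then $\liminf\int_UP_m\ge c_1f(\{z\})$. On the other hand, $(v',v_*')\in U$ implies $|g|\ge\eta/2$ and $|V_3+\frac12|g|\omega_3-z_3|<r$. Exchanging the velocities before and after collision, we get
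\[
\int_UP_m'\le\frac{\tau(4r/\eta)}{\rho_m}\iint_{|g|\ge\eta/2}F_mF_{m*}\le C_\eta\,\tau(4r/\eta)\,N(F_m).
\]
By \eqref{DL}, $c_1f(\{z\})\le C_\eta\Lambda\tau(4r/\eta)+C/\log\Lambda$. Letting $r\to0$ and then $\Lambda\to\infty$ gives a contradiction.

\smallskip
\emph{Step 3. Absolute continuity.} Integrating \eqref{DL} in $(v_*,\omega)$ gives
\begin{equation}\label{dom}
f_m\le\Lambda G(f_m)+q_m,\qquad q_m\ge0,\qquad\|q_m\|\le\frac{4D(F_m)}{c_0\log\Lambda}.
\end{equation}
Let $m\to\infty$ and then $\Lambda\to\infty$. We obtain $f\ll G(f)$, and therefore $G(f)\ll G(G(f))$. By Lemma \ref{lemfour}, $f$ is absolutely continuous. In particular $\int\xi^2df>0$, so $\rho_m\le p_1/\int\xi^2f_m$ is bounded. With \eqref{tail}, this proves the assertions on moments.

The inequality for $N$ holds because its kernel is continuous and nonnegative. The set $\{g=0\}$ is null for $f\otimes f$, so $P_m$ and $P_m'$ converge narrowly to $P$ and $P'$. Since $4D$ is the sum of the relative entropies of these two measures with respect to each other, the inequality for $D$ follows from lower semicontinuity.

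\smallskip
\emph{Step 4. The case $D(F_m)\to0$.} Both $f_m$ and $G(f_m)$ have mass one. Using \eqref{dom} with $\Lambda$ close to $1$, we see that $\|f_m-G(f_m)\|\to0$. Hence $\|f_m-G(G(f_m))\|\le3\|f_m-G(f_m)\|\to0$, and Lemma \ref{lemfour} gives convergence in $L^1$. Finally $D(F)=0$ and $b>0$ almost everywhere, so $F$ is a Maxwellian.
\end{proof}

\subsection{The limit and its far field}
Let $F_n$ be given by Lemma \ref{lemunif}. We complete the proof in three steps.

\smallskip
\noindent\emph{Step 1. A solution in the mass variable.} By \eqref{DL} and \eqref{nondeg}, for $\eta>0$ and $\Lambda>1$,
\begin{equation}\label{equi}
\int_{|\xi|\ge\eta}\big(F_n+G(F_n)\big)\,dv\le\frac{(1+\Lambda)p_1}{\eta^2}+\frac{4D(F_n)}{\log\Lambda}.
\end{equation}
The left side is therefore equi-integrable in $y$. For $\varphi\in C_c(\{\xi\ne0\})$, Lemma \ref{lemunif}(b) gives
\begin{equation}\label{weakn}
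\int\xi\varphi F_n(y)\,dv=\int\xi\varphi F_n(0)\,dv+\int_0^y\!\!\int\varphi\,\big(G(F_n)-F_n\big)\,dv\,dy'+o(1)
\end{equation}
as $n\to\infty$, uniformly in $y$. By the Arzel\`a--Ascoli theorem and a diagonal argument, we may assume that for every $y\ge0$, $F_n(y)$ converges against all such $\varphi$ to a measure $F(y)$ on $\{\xi\ne0\}$. We extend $F(y)$ by zero to the plane $\xi=0$. We may also assume that $(p,K_1,K_2,K)$ converges uniformly to a constant vector $(\bar p,\bar K_1,\bar K_2,\bar K)$. Then, for every $y$,
\begin{equation}\label{fatou}
\int\xi^2\jv^2F(y)\le\bar p+\bar K .
\end{equation}

By Lemma \ref{lemunif}(c), $F_n(0)\rightharpoonup F(0)$ weakly in $L^1(|\xi|\jv^3dv)$. Thus $F(0)$ satisfies the wall condition of \eqref{slab}, has $J_0=0$, and has the moments $\bar p,\bar K_1,\bar K_2,\bar K$. Since $\int_{\xi>0}\xi\Phi\,dv=j$, its outgoing mass flux is $j$. Hence $\alpha\Phi=\alpha\MP F(0)+R$, which proves \eqref{bcM}.

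Put $Z_n=N(F_n)+D(F_n)$. By Fatou's lemma, $\liminf Z_n(y)<\infty$ for almost every $y$. Fix such a $y$, and any subsequence on which $Z_n(y)$ is bounded. By Lemma \ref{lemcomp}, its narrow limit points do not charge the plane $\xi=0$, so they all equal $F(y)$. Therefore, for almost every $y$, the measure $F(y)$ belongs to $L^1(\jv^kdv)$, satisfies \eqref{nondeg}, and has
\begin{equation}\label{mom}
J_0=0,\qquad(p,K_1,K_2,K)=(\bar p,\bar K_1,\bar K_2,\bar K).
\end{equation}
The same lemma gives $(D+sN)(F(y))\le\liminf(D+sN)(F_n(y))$ for each $s>0$. Integrate over bounded intervals, and take first $s\to0$ and then $s=1$. This yields
\begin{equation}\label{limbd}
\int_0^\infty D(F)\,dy+\sup_{y_0\ge0}\int_{y_0}^{y_0+1}N(F)\,dy\le C .
\end{equation}

For every $A>0$, the narrow convergence just proved shows that
\[
\mathbf 1_{\{Z_n\le A\}}\int\varphi\,\{G(F_n)-G(F)\}\,dv\to0\qquad\text{for almost every }y .
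\]
The set $\{Z_n>A\}$ meets a given bounded interval in measure $O(1/A)$. So the integral tends to zero locally in measure. By \eqref{equi} and Vitali's theorem, we can pass to the limit in \eqref{weakn}:
\begin{equation}\label{mild}
\xi F(y)=\xi F(0)+\int_0^y\big(G(F)-F\big)(y')\,dy',\qquad y\ge0 .
\end{equation}
The right side belongs to $L^1(\{|\xi|\ge\eta\})$ for each $\eta>0$, since \eqref{equi} holds for $F$ as well. Hence every $F(y)$ is a function, and \eqref{mild} defines a representative which is locally absolutely continuous in $y$ for almost every $v$.

\smallskip
\noindent\emph{Step 2. Convergence to a Maxwellian.} At most one Maxwellian $M$ has the moments \eqref{mom}, because its parameters must satisfy
\[
u_\infty=(\bar K_1/\bar p,\ \bar K_2/\bar p,\ 0),\qquad5T_\infty=\bar K/\bar p-|u_\infty|^2,\qquad\rho_\infty T_\infty=\bar p .
\]
Discard the null set of Step 1. By \eqref{limbd}, there are sequences $y_m$ along which $N(F)$ is bounded and $D(F)\to0$. By Lemma \ref{lemcomp}, the Maxwellian $M$ exists, and $F(y_m)\to M$ in $L^1$ along every such sequence. In other words, for all $A,r>0$ there is $s>0$ such that $N(F(y))\le A$ and $D(F(y))\le s$ imply $\|F(y)-M\|\le r$. Using \eqref{limbd} once more, we find
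\begin{equation}\label{meas}
\big|\{y\in[y_0,y_0+1]:\ \|F(y)-M\|>r\}\big|\to0\quad\text{as }y_0\to\infty,\quad\text{for every }r>0 .
\end{equation}

The map $G$ is continuous in $L^1$ at $M$, and $G(M)=M$. So \eqref{meas} and \eqref{equi} for $F$ give
\[
\int_{y_0}^{y_0+1}\!\!\int_{|\xi|\ge\eta}|G(F)-F|\,dv\,dy\to0\qquad\text{as }y_0\to\infty .
\]
By \eqref{mild}, the oscillation of $F$ in $L^1(\{|\xi|\ge\eta\})$ over $[y_0,y_0+1]$ tends to zero. With \eqref{meas}, this shows that $F(y)\to M$ in $L^1(\{|\xi|\ge\eta\})$ as $y\to\infty$, with no exceptional set. The right side of \eqref{fatou} equals $\int\xi^2\jv^2M\,dv$. By dominated convergence,
\begin{equation}\label{scheffe}
\int\xi^2\jv^2|F(y)-M|\,dv\le2\int\xi^2\jv^2(M-F(y))_+\,dv\to0 .
\end{equation}

\smallskip
\noindent\emph{Step 3. Return to the variable $x$.} For almost every $y$, we have $c_0\le\rho(y)<\infty$. Thus $X(y)=\int_0^y\rho^{-1}dy'$ is Lipschitz, with positive derivative almost everywhere. By \eqref{meas}, $X(y+1)-X(y)\to1/\rho_\infty$. Hence $X$ maps $[0,\infty)$ onto itself, and its inverse $Y$ is locally absolutely continuous, with $Y'=\rho(Y)$. By \eqref{mild}, the function $F(Y(x),v)$ is a mild solution of
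\[
\xi\pa_xF=\rho\,(G(F)-F)=Q(F,F).
\]
It satisfies \eqref{bcM} and \eqref{inv} by Steps 1 and 2. The first term of \eqref{conv} tends to zero by \eqref{scheffe}. The second equals
\[
\int_{Y(x)}^{Y(x+1)}\frac{\|F(y)-M\|}{\rho(y)}\,dy .
\]
Here the integrand is at most $1+\rho_\infty/c_0$, and the length of the interval stays bounded. So this term tends to zero by \eqref{meas}, and Theorem \ref{thmM} is proved. \qed

\appendix
\section{Known results used in the proofs}\label{app}

The following is \cite[Theorem 1.5]{HW} (numbered as in the arXiv version), with the weight $\jv^3$ and in our notation.

\begin{theorem}\label{thmHW}
Assume {\rm(HS)}. Let $p>0$, and let $\s_0>0$ be sufficiently small. Suppose that \eqref{comp} holds and
\[
A:=\|\nu^{-1}S\|_{Y_{\s_0}}+\|\jv^3\mu^{-1/2}R\|_{L^\infty(\xi>0)}<\infty .
\]
Then \eqref{lin} has a solution $(f,f^\infty)$ with $f^\infty\in\mathcal N_0$, $|f^\infty|\le CA$, and $\|f\|_{Y_\s}\le CA/(\s_0-\s)$ for $0<\s<\s_0$.
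\end{theorem}

For hard spheres, the kernel $\kappa$ is continuous off the diagonal. Grad's estimate (see \cite{CIP} or \cite[Appendix A]{HW}) reads
\[
\sqrt{\frac{\mu(u)}{\mu(v)}}\,|\kappa(v,u)|\le\frac C{|v-u|}\,e^{-\frac{|v-u|^2}8-\frac{(|v|^2-|u|^2)^2}{8|v-u|^2}}+C|v-u|\,e^{-\frac{|v|^2+|u|^2}4}.
\]
It implies the following two bounds, the second by completing the square:
\begin{align}
|\kappa(v,u)|&\le C\sqrt{\mu(v)/\mu(u)}\ |v-u|^{-1}e^{-|v-u|^2/16},\label{grad1}\\
|\kappa(v,u)|&\le C|v-u|^{-1}+C|v-u|\,\mu(v).\label{grad2}
\end{align}

For cutoff Maxwell molecules and a finite measure $h$, Bobylev's identity \cite{Bo} is
\begin{equation}\label{bob}
\widehat{Q_+(h,h)}(\zeta)=\int_{\Sp}b\Big(\frac\zeta{|\zeta|}\cdot\omega\Big)\,\hat h(\zeta^+)\,\hat h(\zeta^-)\,d\omega,\qquad\zeta^\pm=\frac{\zeta\pm|\zeta|\omega}2 .
\end{equation}

Finally, we use two standard facts about entropy. Relative entropy is jointly lower semicontinuous under narrow convergence. A nonzero function $0\le F\in L^1(\jv^2dv)$ with $F'F_*'=FF_*$ almost everywhere is a Maxwellian; see \cite{CIP,Vi}.

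\end{document}
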